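# Zariski dense orbits via Hilbert irreducibility: Zhang's conjecture and non-resonant maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove S.-W. Zhang's conjecture that every polarized endomorphism of a projective variety over $\overline{\mathbb Q}$ has an algebraic point with Zariski dense orbit. More generally, we prove the Zariski dense orbit conjecture, in every dimension, for all dominant rational self-maps whose cohomological Lyapunov multipliers satisfy a non-resonance condition. We also prove it for all rational self-maps of surfaces, for all rational self-maps of threefolds except those with $\lambda_1=\lambda_2=\lambda_3$, and for all surjective endomorphisms of Fano manifolds. As an application, rational points are potentially dense on the variety of lines of every smooth cubic fourfold over a number field.

## 1. Introduction

Throughout, $\mathbf k$ is an algebraically closed field of characteristic zero, $X$ is an irreducible projective variety of dimension $d\ge1$ over $\mathbf k$, and $f:X\dashrightarrow X$ is a dominant rational map. A point has a *dense orbit* if its forward orbit is well defined and Zariski dense.

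Let $\lambda_0,\dots,\lambda_d$ be the dynamical degrees of $f$. The *cohomological Lyapunov multipliers* $\mu_i=\lambda_i/\lambda_{i-1}$ satisfy
$$\mu_1\ge\dots\ge\mu_d>0,\qquad \mu_1\cdots\mu_d=\lambda_d=\deg f .$$

Song, Xie and Yang [SXY] proved that, for an endomorphism, the arithmetic degree $\alpha_f(x)$ of a point with dense orbit is one of the $\mu_i$. The Kawaguchi–Silverman conjecture predicts that it is $\mu_1$. Over $\overline{\mathbb Q}$, however, it has not been known that points with dense orbit exist, even for endomorphisms of $\mathbb P^3$.

**Zariski dense orbit conjecture (ZDO).** *Either $f$ has a nonconstant invariant rational function, or some point of $X(\mathbf k)$ has a dense orbit.*

This is [MS, Conjecture 7.14]; see also [ABR]. It extends Zhang's conjecture [Zh, Conjecture 4.1.6] that a dense orbit exists when $f$ is a *polarized* endomorphism, meaning that $f^*L\simeq L^{\otimes q}$ with $L$ ample and $q\ge2$.

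### Previous results

ZDO holds over uncountable fields by Amerik and Campana [AC]. Over countable fields, the main known cases are the following.

- Birational maps of surfaces, polynomial endomorphisms of $\mathbb A^2$, and endomorphisms of projective surfaces. See Xie [X17, X25] and the references there.
- Split polynomial maps [MS] and endomorphisms of $(\mathbb P^1)^d$ (Xie and Tucker, in [X25]).
- Endomorphisms of abelian and semiabelian varieties [GSc, GSa].
- Generic endomorphisms of $\mathbb P^d$ [Fa], and maps having a fixed point with multiplicatively independent eigenvalues [ABR].
- Birational maps over $\overline{\mathbb Q}$ with $\lambda_1>\lambda_3$, by Matsuzawa and Xie [MX], following [JSXZ, MW].

To my knowledge, Zhang's conjecture was open in every dimension $d\ge3$.

### New results

**Theorem A.** *If $\lambda_d>\lambda_{d-1}$, then some point of $X(\mathbf k)$ has a dense orbit.*

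A polarized endomorphism has $\lambda_i=q^i$, so **Zhang's conjecture holds in all dimensions**.

For general maps, call a subset $I\subset\{1,\dots,d\}$ *resonant* if
$$\prod_{i\in I}\mu_i=1,\qquad 1\notin I\ \text{ when }\mu_1>1,\qquad d\notin I\ \text{ when }\mu_d<1 .$$
The empty set is always resonant.

**Theorem B.** *Every dense open subset of $X$ contains a well-defined orbit of a $\mathbf k$-point whose Zariski closure has codimension $|I|$ for some resonant set $I$. Moreover:*

1. *If only the empty set is resonant, then $f$ has a dense orbit.*
2. *If every resonant set has at most one element, then ZDO holds for $f$.*

*When $\mathbf k=\overline{\mathbb Q}$, the dense orbits in (1) and (2) can be chosen with $\alpha_f(x)=\lambda_1$.*

**Corollary C.** *ZDO holds in each of the following cases.*

- (a) *$d=2$.*
- (b) *$d=3$, and $\lambda_1,\lambda_2,\lambda_3$ are not all equal.*
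- (c) *$d\ge3$, and either $\lambda_d>\lambda_{d-2}$ or $\lambda_1>\lambda_3$.*
- (d) *$f$ is a surjective endomorphism of a Fano manifold, a projective toric variety, or a Mori dream space.*

Amerik and Voisin [AV] proved potential density of rational points on the variety of lines of a sufficiently general cubic fourfold. Whether Voisin's self-map of this variety has a dense algebraic orbit remained open [Am14].

**Theorem D.** *For every smooth cubic fourfold over $\mathbf k$, Voisin's map on its variety of lines has a dense orbit. If the cubic is defined over a number field, rational points on its variety of lines are therefore potentially dense.*

We do not prove ZDO in full. For example, birational maps of threefolds with $\lambda_1=1$ are not covered. Nor do we prove the Kawaguchi–Silverman conjecture for arbitrary dense orbits.

### Method and credits

On a suitable $p$-adic disc, an iterate $g$ of $f$ is the time-one map of an analytic flow. For $x$ in this disc, the closure $Z$ of the forward $g$-orbit is irreducible and smooth at $x$, and it contains one preimage of $x$. Since $Z$ is defined over the field of definition of $x$, it contains every Galois conjugate of that preimage. By Hilbert irreducibility we can choose $x$ so that all its preimages are conjugate. Then $\deg(g|_Z)=\deg g$, which gives Theorem A.

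For Theorem B we also prove a geometric analogue of [SXY]. Away from a proper closed set, the multipliers of a periodic subvariety are close to multipliers of $f$, counted with multiplicity (Proposition 4.3).

The $p$-adic construction is due to Bell–Ghioca–Tucker [BGT], Amerik [Am11] and Poonen [Po]. Section 4 extends Xie's recursive inequalities [X24], and the forward height argument in Section 5 follows [MX]. Hilbert irreducibility is used in [X25, MX] to find points satisfying local conditions. I also recall that H. Pasten has used it to construct dense orbits on surfaces. The new steps are Propositions 3.1 and 4.3 and the use of heights along backward $p$-adic orbits.

### Notation

Fix a very ample divisor $L$ on $X$. Let $L_n$ denote its pullback by $f^n$ to a birational model on which the iterates under consideration are morphisms. Intersection numbers do not depend on the model. Put
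$$\delta_i(n)=(L_n^i\cdot L_0^{d-i}),\qquad\text{so that}\qquad \lambda_i=\lim_{n\to\infty}\delta_i(n)^{1/n}.$$
See [Da] for the existence and log-concavity of these limits.

Call a dense open set $V\subset X$ *good* if it is smooth and affine and $f$ restricts to an étale morphism $V\to X$. Every dense open set contains a good one.

## 2. Orbit closures in a $p$-adic disc

**Lemma 2.1.** *Let $V$ be good, and let $K_0\subset\mathbf k$ be a finitely generated field of definition of $X,f,L,V$. There exist a finitely generated field $K$ with $K_0\subset K\subset\mathbf k$, an embedding of $K$ as a dense subfield of a finite extension $F$ of some $\mathbb Q_p$, a nonempty open set $U\subset V(F)$, and an iterate $g=f^N$ with the following properties.*

1. *We have $f^n(U)\subset V(F)$ for all $n\ge0$, and $g$ maps $U$ bijectively onto itself.*
2. *For $x\in U$, put $x_n=(g|_U)^n(x)$ for $n\in\mathbb Z$. For every regular function $\phi$ on $V_{\overline F}$, the function $n\mapsto\phi(x_n)$ is given by a power series, over a finite extension of $F$, that converges on the closed unit disc.*

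*These properties persist when $N$ is replaced by a multiple.*

*Proof.* Spread out over a finitely generated ring $R\subset\mathbf k$ that is smooth over $\mathbb Z[1/2]$ and whose fraction field contains $K_0$. We obtain a smooth affine $R$-scheme $\mathcal V$ with geometrically irreducible fibres, a fibrewise dense open subscheme $\mathcal V'$, and an étale morphism $f:\mathcal V'\to\mathcal V$.

Choose a closed point $s\in\operatorname{Spec}R$, with residue field $\mathbb F_q$ of characteristic $p\ge3$. Hrushovski's theorem, in the form proved in [Va], says that an irreducible correspondence on a geometrically irreducible $\mathbb F_q$-variety, dominant over both factors, meets the graph of $\mathrm{Fr}_q^a$ for all large $a$. Hence there is $y\in\mathcal V'_s(\overline{\mathbb F}_q)$ with $f(y)=\mathrm{Fr}_q^a(y)$. Then $f^n(y)=\mathrm{Fr}_q^{an}(y)$ for all $n$. So $y$ is periodic and its cycle lies in $\mathcal V'_s$.

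Let $\mathcal O=W(\mathbb F_q(y))$ and $F=\mathcal O[1/p]$. The homomorphisms $R\to\mathcal O$ lifting $s$ form a polydisc, on which each nonzero element of $R$ is a nonzero power series. Since $R$ is countable, Baire's theorem gives an injective such homomorphism. Let $K$ be obtained from $\operatorname{Frac}R$ by adjoining a root of unity that generates $F$ over $\mathbb Q_p$.

Let $U\subset\mathcal V(\mathcal O)$ be the residue disc of $y$. The completed local ring at $y$ is $\mathcal O[[z_1,\dots,z_d]]$, and setting $z=pu$ identifies $U$ with $\mathcal O^d$. An iterate of $f$ fixing $y$ is given in the coordinates $u$ by an element of $\mathcal O\langle u\rangle^d$. By étaleness, its reduction modulo $p$ is an invertible affine map. A further iterate $g$ is therefore the identity modulo $p$.

As $p\ge3$, Poonen's theorem [Po] gives $\Phi\in\mathcal O\langle u,t\rangle^d$ with $\Phi(u,n)=g^n(u)$ for all $n\ge0$. By continuity, $\Phi$ defines an action of $\mathbb Z_p$ on $U$. Both assertions follow. ∎

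Let $\overline K$ be the algebraic closure of $K$ in $\mathbf k$, and extend the embedding to $\overline K\to\overline F$. Call $x\in U$ *algebraic* if it lies in $X(\overline K)$. In that case every $x_n$ is algebraic, because $g$ is étale at the points of $U$. Let $Z_x$ be the Zariski closure of $\{x_n:n\ge0\}$.

**Lemma 2.2.** *Let $x\in U$ be algebraic and put $Z=Z_x$.*

1. *$Z$ is geometrically irreducible and is defined over $K(x)$.*
2. *For every infinite set $S\subset\mathbb Z$, the closure of $\{x_n:n\in S\}$ is $Z$. In particular, $x_n\in Z$ for all $n\in\mathbb Z$, and $g$ induces a dominant rational self-map of $Z$.*
3. *$Z$ is smooth at $x$.*

*Proof.* By Strassmann's theorem, a power series as in Lemma 2.1(2) is either zero or has finitely many zeros in $\mathbb Z$. So a function that vanishes at $x_n$ for infinitely many $n$ vanishes at every $x_n$, and the ideal of such functions is prime. The points $x_n$ with $n\ge0$ are rational over $K(x)$. This proves (1) and (2).

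By density, some $x_n$ with $n\ge0$ is a smooth point of $Z$. The map $g^n$ is étale at $x$, so near $x$ the preimage of $Z$ under $g^n$ is smooth of dimension $\dim Z$. This preimage contains $Z$ near $x$, and hence coincides with $Z$ near $x$. ∎

## 3. Orbit closures of full degree

We use the following standard fact. Zariski's main theorem reduces it to the case of a finite morphism.

**(F)** *If $u:S\to T$ is a dominant quasi-finite morphism of irreducible varieties, a geometric fibre over a normal point of $T$ has at most $\deg u$ points.*

**Proposition 3.1.** *Let $x\in U$ be algebraic, and suppose that $[K(x_{-1}):K(x)]\ge\deg g$. Then $\deg(g|_{Z_x})=\deg g$.*

*Proof.* Put $Z=Z_x$, and let $W\subset X$ be the open set where $g$ is defined and étale. By Lemma 2.2, $Z\cap W$ is defined over $K(x)$ and contains $x_{-1}$. It therefore contains every conjugate of $x_{-1}$ over $K(x)$. There are at least $\deg g$ such conjugates, and $g$ maps each of them to $x$.

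The morphism $g:Z\cap W\to Z$ is dominant and quasi-finite, and $x$ is a smooth point of $Z$. By (F), $\deg(g|_Z)\ge\deg g$.

The reverse inequality follows by applying (F) to $g:W\to X$ at a general point of $Z$, which is a smooth point of $X$. ∎

We now produce such points. Let $X'$ be the graph of $(g,g^2)$. The projection $X'\to X$ is an isomorphism near each point of $U$, so we may regard $U$ as a subset of $X'(F)$.

**Lemma 3.2.** *There are a geometrically integral curve $C\subset X'$ of class $L_N^{d-1}$ and infinitely many algebraic points $x\in U$ such that*
$$x_{-1}\in C,\qquad [K(x):K]\le(L^d),\qquad [K(x_{-1}):K(x)]\ge\deg g .$$

*Proof.* Choose a finite morphism $\pi:X\to\mathbb P^d$ over $K$ with $\pi^*\mathcal O(1)=L$. The morphism $\rho=\pi\circ g:X'\to\mathbb P^d$ has degree $(L^d)\deg g$.

The set $U$ is Zariski dense and $\pi$ is generically étale, so $\pi(U)$ contains a nonempty open set $\Omega\subset\mathbb A^d(F)$. Since $K$ is dense in $F$, the pairs $(a,b)\in(\Omega\cap K^d)\times K^d$ are Zariski dense in $\mathbb A^{2d}$. By Bertini's theorem we can choose such a pair so that the line $\ell=\overline{\{a+tb\}}$ has geometrically integral preimage $C=\rho^{-1}(\ell)$, of degree $\deg\rho$ over $\ell$. After multiplying $b$ by a power of $p$, we have $a+\mathbb Zb\subset\Omega$.

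Over a finitely generated field $K$ of characteristic zero, an irreducible polynomial in $K(T)[Y]$ remains irreducible under infinitely many specializations $T\mapsto t\in\mathbb Z$. This is Hilbert's irreducibility theorem [La, Chapter 9]. Hence, for infinitely many $t\in\mathbb Z$, the fibre $\rho^{-1}(a+tb)$ is a single closed point of degree $\deg\rho$ over $K$.

For each such $t$, choose $x\in U$ with $\pi(x)=a+tb$. Then $x$ is algebraic, and $[K(x):K]\le\deg\pi=(L^d)$. The point $x_{-1}$ lies in $\rho^{-1}(a+tb)$, so $[K(x_{-1}):K]=(L^d)\deg g$. The last inequality follows. ∎

**Lemma 3.3.** *Let $Z\subset X$ be irreducible of dimension $k$. Suppose that its generic point has a well-defined orbit and is fixed by $g=f^N$. Then $\lambda_i(g|_Z)\le\lambda_i(g)$ for $0\le i\le k$.*

*Proof.* Choose irreducible varieties $Z=Y_k\subset Y_{k+1}\subset\dots\subset Y_d=X$ with $\dim Y_j=j$. Choose $c$ such that each $Y_j$ with $j<d$ lies in the zero divisor of a nonzero section of $cL|_{Y_{j+1}}$.

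Consider any birational model of $X$ that is an isomorphism over the generic point of $Z$. On it, the strict transform of $Y_j$ is a component of the zero divisor of the pulled-back section. By induction on $j$, for nef divisors $D_1,\dots,D_k$ on the model, the strict transform $Z'$ of $Z$ satisfies
$$(D_1\cdots D_k\cdot Z')\le c^{d-k}(D_1\cdots D_k\cdot L_0^{d-k}).\tag{3.1}$$
Apply this to $L_{nN}^i\cdot L_0^{k-i}$ on the graph of $g^n$, take $n$-th roots, and let $n\to\infty$. ∎

**Proof of Theorem A.** The hypothesis says $\mu_d>1$. Hence all $\mu_i>1$, and $\lambda_k<\lambda_d$ for every $k<d$. Take $x$ from Lemma 3.2 and put $k=\dim Z_x$. Proposition 3.1 and Lemma 3.3 give
$$\lambda_d^N=\deg g=\deg(g|_{Z_x})=\lambda_k(g|_{Z_x})\le\lambda_k^N .$$
Therefore $k=d$. ∎

For an endomorphism of $\mathbb P^d$ of degree at least two, the argument shows that every $K$-rational point of $U$ outside a thin set has a dense orbit.

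## 4. Multipliers of periodic subvarieties

We use two inequalities for nef $\mathbb R$-divisors on a projective variety of dimension $n$.

- **Siu's inequality** [Laz, Theorem 2.2.15]. If $(A^n)>n(A^{n-1}\cdot B)$, then $A-B$ is big. In particular, it is $\mathbb R$-linearly equivalent to an effective divisor.
- **The reverse Khovanskii–Teissier inequality** ([Da]; [JL, Theorem 3.5]). For a constant $c_n$ depending only on $n$,
$$(A^n)(B^j\cdot D_1\cdots D_{n-j})\le c_n(B^j\cdot A^{n-j})(A^j\cdot D_1\cdots D_{n-j}).\tag{4.1}$$

The next lemma and the case $e=0$ of Lemma 4.2 are essentially due to Xie [X24].

**Lemma 4.1.** *If $a+b+c=d$, then $\lim_{m\to\infty}(L_{2m}^a\cdot L_m^b\cdot L_0^c)^{1/m}=\lambda_a\lambda_{a+b}$.*

*Proof.* We may assume $a+b\ge1$. First apply (4.1) with $A=L_m$, $B=L_{2m}$ and $j=a$. Then apply it on a general complete intersection of class $L_0^c$, with $A=L_m$, $B=L_0$, $j=b$ and all $D_i=L_{2m}$. These give, respectively, the upper and lower bounds in
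$$\frac{\delta_{a+b}(m)\,\delta_a(2m)}{c_{a+b}\,\delta_a(m)}\le(L_{2m}^a\cdot L_m^b\cdot L_0^c)\le\frac{c_d\,\delta_a(m)\,\delta_{a+b}(m)}{(L^d)} .$$
Both bounds grow at the rate $\lambda_a\lambda_{a+b}$. ∎

**Lemma 4.2.** *Let $0<\alpha\le\beta$. Suppose that exactly $e<d$ of the numbers $\mu_1,\dots,\mu_d$ lie in $[\alpha,\beta]$, and put*
$$M=\beta^{-m}L_{2m}+\alpha^mL_0 .$$
*For every sufficiently large $m$ there is a dense open set $V\subset X$ with the following property. Let $Y$ be a projective variety of dimension $k>e$, and let $u:Y\dashrightarrow X$ be a rational map whose image meets $V$. Let $D$ be a product of $k-e-1$ nef divisors on a model of $Y$. Then*
$$\big(u^*M\cdot(u^*L_m)^e\cdot D\big)\ge2\big((u^*L_m)^{e+1}\cdot D\big).\tag{4.2}$$
*If $e=0$, then moreover $M-2L_m$ is $\mathbb R$-linearly equivalent to an effective divisor lying over $X\setminus V$.*

*Proof.* **Step 1: a numerical estimate.** Suppose that $r$ multipliers exceed $\beta$ and $s$ are less than $\alpha$, so that $r+s=d-e$. Put $P_a=\lambda_a\beta^{-a}$ and $Q_c=\lambda_{d-c}\alpha^c$. By Lemma 4.1,
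$$\lim_{m\to\infty}(M^{d-j}\cdot L_m^j)^{1/m}=\max_{a+c=d-j}P_aQ_c .$$
If $a+c=r+s-1$, then $a<r$ or $c<s$. In the first case $P_{a+1}>P_a$, and in the second $Q_{c+1}>Q_c$. So the limit is strictly larger for $j=e$ than for $j=e+1$. Put $\kappa=2d^e$. For all large $m$ we have
$$(M^{d-e}\cdot L_m^e)>(d-e)\,\kappa\,(M^{d-e-1}\cdot L_m^{e+1}).\tag{4.3}$$
Fix such an $m$.

**Step 2: pencils.** Let $X_1$ be a smooth model on which $f^m$ and $f^{2m}$ are morphisms. Choose general sections $s_0,\dots,s_d$ of the base point free divisor $L_m$ on $X_1$. On a higher smooth model $X_2$, each $s_i/s_0$ with $1\le i\le d$ is a morphism to $\mathbb P^1$. Let $H_i$ be its polar divisor. Then $H_i$ is nef and $H_i^2=0$. Since $s_0,\dots,s_d$ have no common zero,
$$H_i\le\operatorname{div}(s_0)\le H_1+\dots+H_d .\tag{4.4}$$

For $J\subset\{1,\dots,d\}$ with $|J|=e$, put $H_J=\prod_{i\in J}H_i$. This is the class of a general fibre of $X_2\to(\mathbb P^1)^J$. The locus $\{s_0=0,\ s_i=0\ (i\in J)\}$ has codimension $e+1$ in $X_1$. Hence a general fibre pushes forward to the whole complete intersection $\{s_i=c_is_0\ (i\in J)\}$. Thus $H_J$ and $L_m^e$ have the same intersection numbers with divisors coming from $X_1$.

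Put $A_J=M+t\sum_{i\in J}H_i$. As $t\to\infty$,
$$(A_J^d)=\tfrac{d!}{(d-e)!}\,t^e(M^{d-e}\cdot L_m^e)+O(t^{e-1}),$$
$$d\,(A_J^{d-1}\cdot L_m)=\tfrac{d!}{(d-e-1)!}\,t^e(M^{d-e-1}\cdot L_m^{e+1})+O(t^{e-1}).$$
By (4.3) and Siu's inequality, for large $t$ each $A_J-\kappa L_m$ is $\mathbb R$-linearly equivalent to an effective divisor $E_J$.

Choose $V$ so that $X_2\to X$ is an isomorphism over $V$, and so that $\operatorname{div}(s_0)$ and all the $E_J$ lie over $X\setminus V$. For $e=0$ this proves the last assertion.

**Step 3: restriction to $Y$.** After replacing $Y$ by a model, $u$ lifts to a morphism $Y\to X_2$. The divisors $E_J$ and the differences in (4.4) pull back to effective divisors. Omit $u^*$ from the notation. Since $H_i\cdot H_J=0$ for $i\in J$, intersecting $E_J$ with $H_J\cdot D$ gives
$$\kappa(L_m\cdot H_J\cdot D)\le(M\cdot H_J\cdot D).$$
Using (4.4) one factor at a time, we obtain
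$$\kappa(L_m^{e+1}\cdot D)\le\kappa\,e!\sum_J(L_m\cdot H_J\cdot D)\le e!\sum_J(M\cdot H_J\cdot D)\le d^e(M\cdot L_m^e\cdot D).$$
This is (4.2). ∎

The open set in the next proposition does not depend on the degree or the period of $Z$.

**Proposition 4.3.** *For every $\varepsilon>0$ there is a good open set $V$ with the following property. Let $Z$ be an irreducible subvariety of dimension $k$ whose generic point has its whole orbit in $V$ and is fixed by $f^N$. Put $\nu_i=\mu_i(f^N|_Z)^{1/N}$. Then there is an injection $\iota:\{1,\dots,k\}\to\{1,\dots,d\}$ such that*
$$|\log\nu_i-\log\mu_{\iota(i)}|<\varepsilon\qquad(1\le i\le k).$$

*Proof.* Assume $k\ge1$. By Lemma 3.3, $\nu_1\le\mu_1$. Since $\nu_1\cdots\nu_k\ge1$, every $\nu_i$ lies in the fixed compact interval $[\mu_1^{1-d},\mu_1]$. Cover this interval by finitely many open intervals $(\alpha,\beta)\subset\mathbb R_{>0}$ of two kinds:

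- one interval around each distinct value of the $\mu_i$, with $\log(\beta/\alpha)<\varepsilon$, these intervals having pairwise disjoint closures;
- intervals whose closures contain no $\mu_i$.

It suffices to show that if one of these intervals contains exactly $e$ of the $\mu_i$, then it contains at most $e$ of the $\nu_i$. This is trivial if $e=d$. For every other interval, apply Lemma 4.2 to $[\alpha,\beta]$, $[\alpha,\alpha]$ and $[\beta,\beta]$, with one common large $m$. Let $V$ be a good open set contained in all the resulting open sets.

Suppose that $\nu_{r+1},\dots,\nu_{r+e+1}\in(\alpha,\beta)$. Let $T$ be a large multiple of $mN$. On a model of $Z$, write $L_n$ for the pullback of $L$ by $f^n|_Z$, and put
$$w(n)=(L_n\cdot L_{2T}^r\cdot L_T^e\cdot L_0^{k-r-e-1}).$$
Lemma 4.1, applied to $f^N|_Z$, shows that as $T\to\infty$,
$$\big(w(2T)/w(T)\big)^{1/T}\to\nu_{r+1},\qquad\big(w(T)/w(0)\big)^{1/T}\to\nu_{r+e+1}.$$
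So we may fix $T$ with
$$w(2T)<\beta^Tw(T),\qquad w(0)<\alpha^{-T}w(T).\tag{4.5}$$

For $\theta\in\{\alpha,\beta\}$ and $j\ge1$, apply (4.2) for $[\theta,\theta]$ with $u=f^{(j-1)m}|_Z$. It says that the sequence $j\mapsto\theta^{-jm}w(jm)$ is convex. Together with (4.5), this gives
$$\beta^{-m}w(T+m)<w(T),\qquad\alpha^mw(T-m)<w(T).$$
On the other hand, (4.2) for $[\alpha,\beta]$, with $u=f^{T-m}|_Z$ and $D=L_{2T}^r\cdot L_0^{k-r-e-1}$, gives
$$\beta^{-m}w(T+m)+\alpha^mw(T-m)\ge2w(T).$$
This is a contradiction. ∎

## 5. Proof of Theorem B

As in [SXY, §2.2], we use a height $h\ge1$ on $X(\overline K)$ attached to $L$. It is a Weil height if $K$ is a number field, and a Moriwaki height [Mo] in general. We need two properties.

- **Northcott.** Only finitely many points have bounded height and bounded degree over $K$.
- **(H)** Let $u_j:Y\to X$ be morphisms from a smooth projective variety over $\overline K$. If $\sum c_ju_j^*L$ is $\mathbb R$-linearly equivalent to an effective divisor $E$, then $\sum c_j\,h\circ u_j$ is bounded below outside $\operatorname{Supp}E$.

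### Step 1: choice of the disc

Choose $\varepsilon>0$ so small that:

- distinct elements of $\{0,\log\mu_1,\dots,\log\mu_d\}$ differ by more than $2\varepsilon$;
- every nonzero sum $\sum_{i\in I}\log\mu_i$ has absolute value greater than $d\varepsilon$.

If $\mu_1>1$, put $\theta_+=\mu_1\exp(-\varepsilon)>1$. If $\mu_d<1$, put $\theta_-=\mu_d\exp(\varepsilon)<1$. Neither number is a multiplier. Below, omit any statement about a $\theta_\pm$ that has not been defined.

Choose $m$ and a good open set $V$, inside the prescribed open set, that satisfy Proposition 4.3 and also Lemma 4.2 for the intervals $[\theta_\pm,\theta_\pm]$. Apply Lemma 2.1, with $K_0$ large enough to define the models and divisors involved. Replace $N$ by a large multiple so that $m\mid N$ and
$$\delta_1(N)>\theta_+^N(L^d),\qquad\delta_{d-1}(N)>\theta_-^{-N}\delta_d(N).\tag{5.1}$$

For $\theta=\theta_\pm$, Lemma 4.2 and (H) show that
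$$\theta^{-m}\,h\circ f^{2m}+\theta^m\,h-2\,h\circ f^m$$
is bounded below on $V(\overline K)$. Since $\theta^{-m}+\theta^m>2$, adding a constant to $h$ makes this function nonnegative.

An algebraic point $x\in U$ lies on a two-sided $f$-orbit in $V$ that passes through all the $x_n$. Since $m\mid N$, it follows that
$$n\longmapsto\theta_\pm^{-nN}h(x_n)\quad\text{is convex on }\mathbb Z.\tag{5.2}$$

### Step 2: choice of the point

The curve $C$ of Lemma 3.2 satisfies
$$\frac{(L_{2N}\cdot C)}{(L_N\cdot C)}=\frac{\delta_1(N)}{(L^d)},\qquad\frac{(L_0\cdot C)}{(L_N\cdot C)}=\frac{\delta_{d-1}(N)}{\delta_d(N)}.$$
By (5.1), for small $\tau>0$ the divisors $L_{2N}-(\theta_+^N+\tau)L_N$ and $L_0-(\theta_-^{-N}+\tau)L_N$ have positive degree on $C$.

The points $x$ of Lemma 3.2 have heights tending to infinity, by Northcott. Apply (H) on the normalization of $C$, at the points $x_{-1}$. All but finitely many of these $x$ then satisfy
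$$h(x_1)\ge\theta_+^Nh(x),\qquad h(x_{-1})\ge\theta_-^{-N}h(x).$$
Fix such an $x$. By (5.2),
$$h(x_n)\ge\theta_+^{nN},\qquad h(x_{-n})\ge\theta_-^{-nN}\qquad(n\ge0).\tag{5.3}$$

Put $Z=Z_x$, $k=\dim Z$ and $\nu_i=\mu_i(g|_Z)^{1/N}$. The closure of the $f$-orbit of $x$ also has dimension $k$.

### Step 3: the extreme multipliers of $Z$

If $\theta_+$ or $\theta_-$ is defined, then (5.3) forces $k\ge1$. We claim that
$$\nu_1\ge\theta_+,\qquad\nu_k\le\theta_- .\tag{5.4}$$
By Lemma 2.2(2), a proper closed subset of $Z$ contains $x_n$ for only finitely many $n\in\mathbb Z$. So each instance of (H) on a model of $Z$ applies to $x_n$ once $|n|$ is large.

Suppose $\nu_1<\theta_+$, and choose $\eta$ with $\max(1,\nu_1)<\eta<\theta_+$. For $T=tN$ large, $\eta^TL_0-L_T$ is big on a model of $Z$, by Siu's inequality. Hence
$$h(x_{n+t})\le\eta^Th(x_n)+O(1)\qquad(n\gg0).$$
This gives $h(x_n)=O(\eta^{nN})$ as $n\to\infty$, contradicting (5.3).

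Suppose $\nu_k>\theta_-$, and choose $\eta$ with $\theta_-<\eta<\min(1,\nu_k)$. For $T=tN$ large, Siu's inequality shows that $L_T-\eta^TL_0$ is big on a model of $Z$. Hence
$$h(x_{-n-t})\le\eta^{-T}h(x_{-n})+O(1)\qquad(n\gg0).$$
This gives $h(x_{-n})=O(\eta^{-nN})$, again contradicting (5.3). The claim is proved.

### Step 4: the resonant set

Let $\iota$ be the injection of Proposition 4.3, and let $I$ be the complement of its image. Then $|I|=d-k$. By Proposition 3.1,
$$\nu_1\cdots\nu_k=\deg f=\mu_1\cdots\mu_d .$$
Thus $|\sum_{i\in I}\log\mu_i|\le d\varepsilon$. By the choice of $\varepsilon$, this sum is zero.

If $\mu_1>1$, then (5.4) gives $\log\mu_{\iota(1)}>\log\mu_1-2\varepsilon$, so $\mu_{\iota(1)}=\mu_1$. Likewise, $\mu_{\iota(k)}=\mu_d$ if $\mu_d<1$. After permuting indices that carry equal multipliers, $I$ is resonant. This proves the first assertion of Theorem B, and hence part (1).

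Suppose that $Z=X$ and $\mathbf k=\overline{\mathbb Q}$. By Lemma 2.2(2), the $f$-orbit of $x$ meets every proper closed subset in a finite set. For such orbits, $\alpha_f(x)=\lim h(f^n(x))^{1/n}$ exists and is one of the $\mu_i$ [Ma, Theorem 2.2]. If $\mu_1>1$, then (5.3) forces $\alpha_f(x)=\mu_1$. If $\mu_1=1$, all the multipliers equal $1$. In both cases $\alpha_f(x)=\lambda_1$.

### Step 5: codimension one

Under the hypothesis of (2), the construction always gives either $Z=X$ or a hypersurface. We may assume that $\mathbf k$ is the algebraic closure of a finitely generated field of definition $K_1$. The following lemma then completes the proof. It is a form of Cantat's theorem on invariant hypersurfaces [Ca].

**Lemma 5.1.** *Let $\mathbf k=\overline{K_1}$. Suppose that for every good $V$ there are an irreducible hypersurface $Z$ and an integer $N\ge1$ such that the generic point of $Z$ has its orbit in $V$, is fixed by $f^N$, and $\deg(f^N|_Z)=\deg f^N$. Then $f$ has a nonconstant invariant rational function.*

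*Proof.* We may assume that $X$ is smooth. Fix a good set $V_0$ defined over $K_1$, and take $V\subset V_0$. Let $Z_i$ be the image of $Z$ under $f^i$.

By (F), each map $Z_i\dashrightarrow Z_{i+1}$ has degree at most $\deg f$. The product of $N$ consecutive degrees is $(\deg f)^N$, so each equals $\deg f$. By (F) again, and by étaleness, $f^{-1}(Z_{i+1})\cap V_0=Z_i\cap V_0$.

Let $H$ be the reduced union of the $Z_i$ and their conjugates over $K_1$. Then $f^*H=H$ on $V_0$. Shrinking $V$ repeatedly, we obtain infinitely many such divisors $H$, no two with a common component.

The group $\operatorname{Pic}(X_{K_1})$ is finitely generated, by the Néron–Severi and Mordell–Weil–Néron theorems. So the rational functions whose divisors are integer combinations of these $H$ form, modulo constants, a free abelian group of infinite rank. For each such function $\phi$, the divisor of $f^*\phi/\phi$ is supported on the finitely many components of $X\setminus V_0$.

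Hence there are $\phi_0,\dots,\phi_d$, multiplicatively independent modulo constants, with every $f^*\phi_i/\phi_i$ constant. These $d+1$ functions are algebraically dependent. Their monomials are therefore linearly dependent eigenvectors of $f^*$, so two distinct monomials have the same eigenvalue. Their quotient is nonconstant and invariant. ∎

## 6. Applications

### Proof of Corollary C

**(a)** If $\mu_1>1$, every resonant set is contained in $\{2\}$, and Theorem B applies.

If $\mu_1=1$, then $f$ is birational. If it has finite order, it has a nonconstant invariant function. Otherwise, reduce to $\mathbf k=\overline{K_1}$ and take any good $V$. The proof of Lemma 3.2 shows that the algebraic points of $U$ are Zariski dense in $X$, so one of them, $x$, is not fixed by $g$. The irreducible variety $Z_x$ is then either $X$ or a curve on which $g$ has degree one. Lemma 5.1 finishes the proof.

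**(b)** The hypothesis implies $\mu_1>1$. A resonant set with at least two elements must then be $\{2,3\}$. This requires $\mu_2\mu_3=1$ and $\mu_3\ge1$, so $\mu_2=\mu_3=1$. That is the excluded case.

**(c)** If $\lambda_d>\lambda_{d-2}$, every product of at least two multipliers is at least $\mu_{d-1}\mu_d>1$. If $\lambda_1>\lambda_3$, then $\mu_1>1$, and every product of at least two of $\mu_2,\dots,\mu_d$ is at most $\mu_2\mu_3<1$. In both cases Theorem B(2) applies.

**(d)** For these varieties $\operatorname{Pic}(X)_{\mathbb Q}=N^1(X)_{\mathbb Q}$, and the nef cone has finitely many extremal rays, spanned by semiample divisors $D_i$. The map $f^*$ permutes these rays.

We may replace $f$ by an iterate, because a nonconstant invariant function for an iterate yields one for $f$ by taking symmetric functions. So assume $f^*D_i\sim_{\mathbb Q}q_iD_i$. Each $q_i$ is a positive rational eigenvalue of an integral matrix, hence a positive integer. Put
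$$D=\sum_{q_i=1}D_i,\qquad E=\sum_{q_i>1}D_i .$$
Then $D+E$ is ample.

A sufficiently divisible multiple of $D$ defines a surjective morphism $\phi:X\to Y\subset\mathbb P^n$ with $\phi\circ f=\gamma\circ\phi$, where $\gamma$ is a projective linear automorphism of $Y$. Suppose that $f$ has no nonconstant invariant function. By Rosenlicht's theorem, the Zariski closure of $\langle\gamma\rangle$ has a dense open orbit $Y_0\subset Y$. Every point of $Y_0$ has a dense orbit under every positive power of $\gamma$.

Choose a good set $V\subset\phi^{-1}(Y_0)$, and take $x$ from Lemma 3.2. Then $Z=Z_x$ surjects onto $Y$. Put $b=\dim Y$ and $k=\dim Z$. Since $D^{b+1}=0$,
$$(D^b\cdot E^{k-b}\cdot Z)=(D^b\cdot(D+E)^{k-b}\cdot Z)>0 .$$
So some monomial $\Pi=D^b\cdot D_{i_1}\cdots D_{i_{k-b}}$ has $(\Pi\cdot Z)>0$. By (3.1),
$$(\Pi\cdot E^{d-k})=(\Pi\cdot(D+E)^{d-k})>0 .$$
Hence $(\Pi\cdot D_{j_1}\cdots D_{j_{d-k}})>0$ for some indices with $q_{j_1},\dots,q_{j_{d-k}}\ge2$. The projection formula on $Z$ and on $X$ now gives
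$$\deg g=\deg(g|_Z)\,(q_{j_1}\cdots q_{j_{d-k}})^N .$$
Proposition 3.1 forces $k=d$. ∎

### Proof of Theorem D

Let $Y\subset\mathbb P^5$ be a smooth cubic, $X$ its variety of lines, and $L$ the Plücker class. We compute the geometric invariants over $\mathbb C$. The following facts can be found in [Vo, AV, Am09, Hu].

- $X$ is a hyperkähler fourfold, with symplectic form $\sigma$. For very general $Y$, its transcendental cohomology is the primitive part of $H^2(X,\mathbb Q)$.
- For a general line $\ell\subset Y$, a unique plane is tangent to $Y$ along $\ell$. Voisin's map $f$ sends $\ell$ to the residual line in this plane.
- The construction works in families, away from the lines of the second type and the lines lying in planes contained in $Y$. For every smooth $Y$, these lines form a subset of codimension two in $X$.
- For general $Y$, one has $f^*L=7L$ and $f^*\sigma=-2\sigma$.

Removing a subset of complex codimension two does not change $H^2$. So the action of $f^*$ on $H^2$ is locally constant in the family of all smooth cubics. For very general $Y$, the rational subspace $\ker(f^*+2)$ contains $\sigma$ in its complexification, and hence contains the primitive cohomology. Thus for **every** smooth $Y$, the map $f^*$ acts by $7$ on $L$ and by $-2$ on primitive cohomology.

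In particular, $f^*\sigma^2=4\sigma^2$. So $f$ is étale wherever it is defined, and $\deg f=16$. It contracts no divisor, so $(f^n)^*=(f^*)^n$ on $H^2$, and $\lambda_1=7$.

Let $\omega$ be a Kähler form in the class $L$. Integrating on a resolution of $f^n$ gives
$$\int(f^n)^*(\omega\wedge\sigma\wedge\bar\sigma)\wedge\omega=4^n\int(f^n)^*\omega\wedge\sigma\wedge\bar\sigma\wedge\omega=28^n\int_X\omega^2\wedge\sigma\wedge\bar\sigma .$$
The last integral is positive, and the $(3,3)$-form $\omega\wedge\sigma\wedge\bar\sigma$ is bounded above by a constant multiple of $\omega^3$. Hence $\lambda_3\ge28$. It follows that
$$\mu_1=7>1,\qquad\mu_2\mu_3=\lambda_3/\lambda_1\ge4,\qquad\mu_4=16/\lambda_3<1 .$$
Every resonant set therefore has at most one element, and ZDO holds for $f$ by Theorem B.

If $\phi$ were a nonconstant invariant function, its divisor of zeros would give a nonzero class in $H^2$ fixed by $f^*$, because $f$ is étale outside codimension two. But $1$ is not an eigenvalue of $f^*$. So $f$ has a dense orbit.

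When $\mathbf k=\overline{\mathbb Q}$, this orbit is defined over a single number field. This proves potential density. ∎
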